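\documentclass[11pt]{report}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{prop}{Proposition}[chapter]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corr}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Prim}{Prim}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\supp}{supp}
\newcommand{\inv}{^{-1}}
\newcommand{\unit}{^{(0)}}
\newcommand{\neghalf}{^{-\frac12}}
\newcommand{\sidehat}{^{\wedge}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\St}{\mathcal{S}}
\newcommand{\R}{\mathbb{R}}

\title{Groupoid Crossed Products with Arbitrary Isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

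\begin{document}
\maketitle

\chapter*{Abstract}
We identify the primitive ideal space of a separable crossed product by an
amenable locally compact groupoid, with no restriction on the stabilizers.
Induction makes it homeomorphic to a quotient of the space of primitive
ideals of the stabilizer crossed products, where the latter is topologized
using limits of subgroups. We then determine all groupoids for which
induction gives such a homeomorphism onto its range for every coefficient
algebra. They are the groupoids whose orbits satisfy a local form of
property A. As applications, we prove a conjecture of van Wyk and Williams
and remove the \'etale and growth hypotheses from a theorem of Christensen
and Neshveyev.

\chapter*{Preface}
Let $(A,G,\alpha)$ be a separable groupoid dynamical system and let $S_u$ be
the stabilizer at $u\in G\unit$. The main theorem of Goehle's thesis
\cite[Section 6.3]{thesis} assumes that the stabilizers are abelian, that
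they vary continuously, and that $G\unit/G$ is $T_0$. It concludes that
induction identifies $(A\rtimes G)\sidehat$ with $(A\rtimes S)\sidehat/G$,
where $S$ is the stabilizer subgroupoid. Goehle later removed the
commutativity \cite{goehle2}. Continuity is a more serious matter, since
without it $S$ has no Haar system. What remains is the set and the map
\[
\St=\{(u,P):P\in\Prim(A(u)\rtimes S_u)\},\qquad
\Phi(u,P)=\Ind_{S_u}^GP\in\Prim(A\rtimes G).
\]
We declare $\Omega\subset\St$ to be closed if it has the following property.
Whenever $(u_n,P_n)\in\Omega$, the pairs $(S_{u_n},P_n)$ converge to $(H,Q)$
in Fell's subgroup-representation topology, and $H\subset S_u$, then $\Omega$
contains every $(u,P)$ with $P\supset\Ind_H^{S_u}Q$. Our results are as
follows.
\begin{itemize}
\item If $G$ is amenable then $\Phi$ factors to a homeomorphism of the
$T_0$-ization $(\St/G)^{T_0}$ onto $\Prim(A\rtimes G)$. If we only assume
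that the stabilizers are amenable, we get a homeomorphism onto the range of
$\Phi$ (Theorem \ref{thm:main}).
\item The map $\Phi$ factors to a homeomorphism onto its range for every $A$
if and only if $G$ is \emph{tame} in the sense of Definition \ref{def:tame}
(Theorem \ref{thm:tame}). Not every groupoid is tame, even if its orbit space
is Hausdorff (Example \ref{ex:box}).
\end{itemize}

The problem goes back to Glimm \cite{glimm}, Fell \cite{fell} and Baggett
\cite{baggett}. For discontinuous stabilizers it was solved for actions whose
stabilizers lie in one abelian subgroup by Williams \cite{williams}, and for
proper actions by Echterhoff and Emerson \cite{ee} and Neumann
\cite{neumann}. Van Wyk and Williams \cite{vww} proposed an answer for
$C^*(G)$ when the stabilizers are abelian and proved it in several cases.
The closest work to ours is that of Christensen and Neshveyev, who treat
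$C^*(G)$ for amenable \'etale $G$. They confirmed the proposal of
\cite{vww} for such groupoids in \cite{cn1}. In \cite[Theorem A]{cn2} they
described closures in $\Prim C^*(G)$ when the stabilizers lie in a class
containing the groups of local polynomial growth. Our closure formula is
modeled on theirs, although it uses a single limit pair $(H,Q)$ where they
intersect over all of them. Their paper \cite{cn3} treats certain graded
groupoids and records the general problem as open. Surjectivity of $\Phi$ is
the Effros--Hahn problem. We will reprove what we need of the work of
Sauvageot \cite{sauvageot}, Gootman and Rosenberg \cite{gr}, Renault
\cite{renault} and Ionescu and Williams \cite{iw} on it.

We assume familiarity with groupoid crossed products as in
\cite{thesis,mw}. Chapter \ref{cha:basic} develops restriction to a bundle of
subgroups. Chapter \ref{cha:fine} proves the main result. The idea is to
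extend an induced irreducible representation to a larger crossed product
which remembers the limit subgroups, and to observe that the extension still
lives on a single orbit. Chapter \ref{cha:tame} finds the optimal hypothesis
and is not needed in the amenable case. Chapter \ref{cha:examples} contains
applications.

\chapter{Basic Constructions}
\label{cha:basic}
Section \ref{sec:ind} fixes notation and describes the representations which
live on one orbit. Section \ref{sec:sub} introduces the subgroup bundles that
will replace $S$. In Section \ref{sec:res} we restrict a representation to
such a bundle, induce it back up, and compare the result with the original.

\section{Representations and Induction}
\label{sec:ind}
Throughout, $G$ is a second countable, locally compact Hausdorff groupoid
with Haar system $\lambda$, and $(A,G,\alpha)$ is a separable dynamical
system. We write $X=G\unit$ and $B=A\rtimes_\alpha G$, and set
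$K\cdot v=r(K\cap G_v)$ for $K\subset G$. Representations are nondegenerate
and are extended to multipliers without comment. We write $L\prec L'$ if
$\ker L'\subset\ker L$. The norm of a measure is its total variation.

By the Disintegration Theorem \cite[Theorem 7.12]{mw}, every separable
representation of $B$ is equivalent to one of the form
\begin{equation}
\label{eq:int}
L(f)\xi(v)=\int\pi_v(f(\gamma))U_\gamma\xi(s(\gamma))
\Delta(\gamma)\neghalf\,d\lambda^v(\gamma),\qquad
f\in\Gamma_c(G,r^*\mathcal A),
\end{equation}
on a direct integral $\int^\oplus\HH_v\,d\mu(v)$. Here $\mu$ is
quasi-invariant, $\nu=\int\lambda^vd\mu(v)$, and $U$ and
$\Delta=d\nu/d\nu\inv$ are Borel homomorphisms. There is a conull Borel set
$V$ on which $\pi_v$ is nondegenerate and such that the covariance relation
holds on all of $G|_V$ \cite[Lemma 5.2]{ramsay}. We call $\mu$ the
\emph{measure of $L$}. Its class is that of the spectral measure of
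$C_0(X)\subset M(B)$, and the spectral projection of an invariant Borel set
commutes with $L$.

Induction from a closed subgroupoid $H$ with a Haar system is constructed in
\cite[Section 6.1]{thesis}. After applying $\alpha_\gamma$ pointwise, the
module used there is a completion of the compactly supported sections of
$r^*\mathcal A$ on $s\inv(H\unit)$. The left action is convolution and the
inner product is $\langle f,g\rangle=(f^**g)|_H$. On ideals we have
\begin{equation}
\label{eq:ideal}
\Ind J=\{a:\langle f,ag\rangle\in J\text{ for all }f,g\},
\end{equation}
so induction preserves arbitrary intersections. For a closed subgroup
$H\subset S_u$ we have induction in stages,
$\Ind_H^G=\Ind_{S_u}^G\Ind_H^{S_u}$ \cite{iwfell}.

Our $G$-spaces $Z$ are second countable and locally compact Hausdorff, but
the structure map $q:Z\to X$ need not be open or onto. We let
$G\ltimes Z=\{(\gamma,y):r(\gamma)=q(y)\}$ be the transformation groupoid,
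still write $\lambda$ for its Haar system, and put
$B_Z=q^*A\rtimes(G\ltimes Z)$. Convolution with
$(\gamma,y)\mapsto f(\gamma)$ defines a nondegenerate homomorphism
$\iota:B\to M(B_Z)$. Indeed, in any representation of $B_Z$ this operator is
given by \eqref{eq:int} and is bounded by $\|f\|_I$. The products
$C_0(Z)\iota(B)$ span a dense subspace of $B_Z$, and $\iota(B)\subset B_Z$ if
$q$ is proper.

\begin{lemma}
\label{lem:lift}
Suppose $L$ is a separable representation of $B$ with measure $\mu$, and
$\theta$ is an equivariant Borel section of $q:Z\to X$ defined on an
invariant conull Borel set $X_0$. Then there is a representation $L^\theta$
of $B_Z$ with measure $\theta_*\mu$ such that $L^\theta\circ\iota=L$ and
$L^\theta(B_Z)''=L(B)''$.
\end{lemma}

\begin{proof}
The map $\gamma\mapsto(\gamma,\theta(r(\gamma)))$ is a Borel isomorphism of
$G|_{X_0}$ onto the restriction of $G\ltimes Z$ to the invariant Borel set
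$\theta(X_0)$, and it matches the Haar systems. Use it to transport
$(\mu,\pi,U)$. Then $C_0(Z)$ acts by diagonal operators, and these belong to
$L(B)''$.
\end{proof}

Given $u\in X$ let $X'=G_u/S_u$, $G'=G\ltimes X'$ and $B'=B_{X'}$. The
structure map of $X'$ is a continuous bijection onto $G\cdot u$, and hence a
Borel isomorphism. Since $G'$ is transitive, $\Ind_{S_u}^{G'}$ is implemented
by an imprimitivity bimodule \cite[Section 5.1]{thesis}. Furthermore,
$\Ind_{S_u}^G\sigma=(\Ind_{S_u}^{G'}\sigma)\circ\iota$. The next lemma is a
form of Mackey's imprimitivity theorem.

\begin{lemma}
\label{lem:orbit}
Two representations of $B'$ have the same intertwiners as their compositions
with $\iota$. Hence $\Ind_{S_u}^G$ preserves spaces of intertwiners, and in
particular irreducibility. A separable representation of $B$ is induced from
$S_u$ if and only if its measure is concentrated on $G\cdot u$.
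\end{lemma}

\begin{proof}
Every bounded Borel function on $X'$ is pulled back from $X$. Thus if $L'$ is
a representation of $B'$ then $L'(C_0(X'))\subset L'(\iota(B))''$, and so
$L'(B')''=L'(\iota(B))''$. Applying this to a direct sum gives the first
statement. The measure of $L'\circ\iota$ is concentrated on $G\cdot u$, and
the converse is Lemma \ref{lem:lift} with $Z=X'$.
\end{proof}

\section{Subgroup Bundles}
\label{sec:sub}
Let $\Sigma\unit$ be the space of closed subgroups of $G$ with the Fell
topology. We use the following facts from \cite[Section 1]{renault}; see also
\cite[Section 3]{iw}. Under conjugation $\Sigma\unit$ is a $G$-space with
proper structure map, the section $v\mapsto S_v$ is Borel, and there is a
continuous choice of Haar measures $\beta^H$.

\begin{definition}
A \emph{marked $G$-space} is a $G$-space $Z$ together with a continuous
equivariant map $y\mapsto H_y$ into $\Sigma\unit$ such that
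$H_y\subset S_{q(y)}$ fixes $y$. We mark $\Sigma\unit$ by the identity map.
\end{definition}

For the rest of this chapter $Z$ is marked and $\GG=G\ltimes Z$. The set
$\Sigma=\{(t,y):t\in H_y\}$ is a closed normal subgroup bundle of $\GG$ with
Haar system $\beta^y=\beta^{H_y}$. There is a continuous homomorphism
$\omega:\GG\to(0,\infty)$ such that
\[
\int f\,d\beta^{r(\gamma)}=\omega(\gamma)\int f(\gamma t\gamma\inv)
\,d\beta^{s(\gamma)}(t),
\]
and $\omega=\Delta_y\inv$ on $H_y$, where $\Delta_y$ is the modular function
of $H_y$.

The crossed product $C_Z=q^*A\rtimes\Sigma$ is a $C_0(Z)$-algebra with fibres
$C_Z(y)=A(q(y))\rtimes H_y$ \cite[Section 4.3]{thesis}. We therefore write
its primitive ideals as pairs $(y,Q)$ with $Q\in\Prim C_Z(y)$. When
$Z=\Sigma\unit$ we write $C$ for $C_Z$. The Jacobson topology on the set
$\Prim C$ of pairs $(H,Q)$ is the \emph{subgroup-representation topology} of
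\cite{fell}. Pulling back sections gives a homomorphism $C\to M(C_Z)$, so the
map $(y,Q)\mapsto(H_y,Q)$ from $\Prim C_Z$ to $\Prim C$ is continuous.

As in \cite[Section 3]{iw} and \cite[Section 2]{goehle2}, the formula
\[
\delta_\gamma(c)(t)=\omega(\gamma)\inv\alpha_\gamma(c(\gamma\inv t\gamma))
\]
defines an action of $\GG$ on $C_Z$. It is continuous because it comes from
an isomorphism between the pull backs of $(q^*A,\Sigma)$ along $s$ and $r$.
Hence $G$ acts continuously on $\Prim C_Z$ \cite[Section 4.4]{thesis}. Since
the range map is open, closures of invariant sets are invariant.

Let $\Ind(y,Q)$ be the ideal of $B_Z$ induced from $(y,Q)$ via $\Sigma$. By
\eqref{eq:ideal} it only involves sections on $\GG_y\cong G_{q(y)}$, so
\begin{equation}
\label{eq:pull}
\{a\in B:\iota(a)B_Z\subset\Ind(y,Q)\}=\Ind_{H_y}^GQ.
\end{equation}
The map $f\mapsto\omega(\gamma)^{\frac12}f(\,\cdot\,\gamma\inv)$ takes
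sections on $\GG_{r(\gamma)}$ to sections on $\GG_{s(\gamma)}$. It commutes
with convolution and changes inner products by $\delta_\gamma\inv$. Thus
$\Ind(y,Q)$ depends only on the orbit of $(y,Q)$.

The quotient $R=\GG/\Sigma$ is locally compact Hausdorff, and by normality
its fibre $R^y$ is $H_y\backslash G^{q(y)}$. We write $\dot\eta$ for the class
of $\eta$, and
$f^\flat(\dot\eta)=\int f(\eta t)\,d\beta^{s(\eta)}(t)$.

\begin{lemma}
\label{lem:weil}
\begin{enumerate}
\item[(a)] There is a $\GG$-invariant system of Radon measures
$\dot\lambda^y$ on $R^y$ such that
$\int f\,d\lambda^y=\int f^\flat d\dot\lambda^y$.
\item[(b)] The modular function $\Delta$ of a quasi-invariant measure $\mu$
on $Z$ agrees with $\Delta_y$ on $H_y$ for $\mu$-almost every $y$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that $d\beta^{s(\eta)}(t)\,d\lambda^y(\eta)$ is invariant under
the flip $(\eta,t)\mapsto(\eta t,t\inv)$. Putting $t=\eta\inv h\eta$, the
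measure becomes $\omega(\eta)\inv d\beta^y(h)\,d\lambda^y(\eta)$ and the flip
becomes $(\eta,h)\mapsto(h\eta,h\inv)$. The substitution
$\eta\mapsto h\inv\eta$ produces a factor $\omega(h)$, and inverting $h$
turns this into $\omega(h)\inv\Delta_y(h)\inv=1$.

Part (a): The invariance gives
$\int fg^\flat d\lambda^y=\int f^\flat g\,d\lambda^y$. For $\psi\in C_c(R)$
choose $g\in C_c(\GG)^+$ with $g^\flat=1$ on $\supp\psi$ and let
$\dot\lambda^y(\psi)=\int\psi g\,d\lambda^y$. The identity shows that this is
independent of $g$ and satisfies the stated formula, from which invariance
follows.

Part (b): Consider $d\beta^{s(\eta)}(t)\,d\nu\inv(\eta)$. The flip multiplies
it by $\Delta_{s(\eta)}(t)\inv$, because $\lambda_y$ is right invariant. The
flip also multiplies it by $\Delta(t)\inv$, because
$d\nu\inv=\Delta\inv d\nu$. Finally, two homomorphisms on $H_y$ which agree
almost everywhere are equal.
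\end{proof}

\section{Restricting Representations}
\label{sec:res}
Let $L$ be a separable representation of $B_Z$ on $\HH$, disintegrated over
$Z$ as in \eqref{eq:int}. We shrink the conull set $V$ so that Lemma
\ref{lem:weil}(b) holds on it. For $y\in V$ define a representation of
$C_Z(y)$ by
\[
\rho_y(c)=\int\pi_y(c(t))U_t\Delta(t)\neghalf d\beta^y(t),
\]
and let $\Res L=\int^\oplus\rho_y\,d\mu(y)$. A change of variables gives
\begin{equation}
\label{eq:cov}
U_\gamma\rho_{s(\gamma)}(c)U_\gamma^*=\rho_{r(\gamma)}(\delta_\gamma(c))
\qquad\text{for }\gamma\in\GG|_V.
\end{equation}
For compactly supported sections $c$ on $\Sigma$ and $f$ on $\GG$ set
$c*f(\gamma)=\int c(t)\alpha_t(f(t\inv\gamma))\,d\beta^{r(\gamma)}(t)$.
Fubini's Theorem and covariance give $\Res L(c)L(f)=L(c*f)$. Taking $L$
faithful, we see that $f\mapsto c*f$ extends to a multiplier and that we
obtain a homomorphism $M:C_Z\to M(B_Z)$. Then $\Res L=L\circ M$ for every
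$L$.

\begin{lemma}
\label{lem:resind}
Suppose $\Omega\subset\Prim C_Z$ is invariant and $L$ vanishes on
$\bigcap_{(y,Q)\in\Omega}\Ind(y,Q)$. Then for $\mu$-almost every $y$, each
primitive ideal $Q\supset\ker\rho_y$ satisfies $(y,Q)\in\overline\Omega$.
\end{lemma}

\begin{proof}
Fix $(y,Q)\in\Omega$. For a compactly supported section $g$ on $\GG$ and
$\zeta\in\GG_y$ define $g_\zeta\in C_Z(y)$ by
$g_\zeta(t)=\alpha_\zeta\inv(g(\zeta t))$. The definition of $\omega$ gives
$(c*g)_\zeta=\delta_\zeta\inv(c(r(\zeta)))\,g_\zeta$, where $c(r(\zeta))$ is
the image of $c$ in the fibre. Therefore
\[
\langle f,M(c)g\rangle(y)=\int\alpha_\zeta\inv(f(\zeta))^*\,
\delta_\zeta\inv(c(r(\zeta)))\,g_\zeta\,d\lambda_y(\zeta),
\]
with the first factor acting as a multiplier. Both sides are norm continuous
in $c$, so this holds for all $c\in C_Z$. If $c$ lies in
$I=\bigcap\Omega$ then, by invariance, the integrand lies in $Q$. Hence
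$M(I)B_Z\subset\Ind(y,Q)$. It follows that $\Res L$ vanishes on $I$. Since
$I$ is separable, almost every $\rho_y$ does as well.
\end{proof}

Next we need a concrete form for $\Ind\Res L$. Let
$\dot\nu=\int\dot\lambda^yd\mu(y)$ and let $\HH^\sharp$ be the space of
$\dot\nu$-square integrable sections $\Theta$ with
$\Theta(\dot\eta)\in\HH_{r(\eta)}$. Tensoring $(\pi,U)$ with translation on
the spaces $L^2(R^y)$ gives a representation
\[
L^\sharp(f)\Theta(\dot\eta)=\int\pi_{r(\eta)}(f(\gamma))U_\gamma
\Theta(\gamma\inv\dot\eta)\Delta(\gamma)\neghalf d\lambda^{r(\eta)}(\gamma).
\]

\begin{lemma}
\label{lem:sharp}
The representations $\Ind\Res L$ and $L^\sharp$ are equivalent.
\end{lemma}

\begin{proof}
For a compactly supported section $f$ and $\xi\in\HH$ let
\[
\Theta_{f,\xi}(\eta)=\pi_{r(\eta)}(f(\eta))U_\eta\xi(s(\eta))
\Delta(\eta)\neghalf,\qquad W(f\otimes\xi)=\Theta_{f,\xi}^\flat.
\]
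Using Lemma \ref{lem:weil}(a), covariance, and $\Delta\inv d\nu=d\nu\inv$, we
compute
\begin{align*}
(W(f\otimes\xi),W(g\otimes\xi'))
&=\iint(\Theta_{f,\xi}(\eta t),\Theta_{g,\xi'}(\eta))
\,d\beta^{s(\eta)}(t)\,d\nu(\eta)\\
&=\iint(\pi_y(g^**f(t))U_t\xi(y),\xi'(y))\Delta(t)\neghalf
d\beta^y(t)\,d\mu(y)\\
&=(\Res L(\langle g,f\rangle)\xi,\xi').
\end{align*}
The same calculation with norms shows that the integrals converge
absolutely. Thus $W$ is an isometry, and left invariance of $\lambda$ gives
$W(g*f\otimes\xi)=L^\sharp(g)W(f\otimes\xi)$. If $\Theta$ is orthogonal to
the range of $W$ then
$\int(\Theta_{f,\xi}(\eta),\Theta(\dot\eta))\,d\nu(\eta)=0$. Since $f$ may be
multiplied by any function in $C_c(\GG)$, the integrand vanishes almost
everywhere. Letting $f$ and $\xi$ run through countable fibrewise dense
families and using the nondegeneracy of $\pi_y$, we get $\Theta=0$.
\end{proof}

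\begin{definition}
A \emph{Reiter sequence} for $Z$ is a sequence of Borel functions $g_n\ge0$
on $\GG$ with $\int g_n\,d\lambda^y=1$ for all $y$ such that, for each
$\gamma\in\GG$,
\[
\int|g_n^\flat(\gamma\inv\dot\eta)-g_n^\flat(\dot\eta)|
\,d\dot\lambda^{r(\gamma)}(\dot\eta)\to0.
\]
\end{definition}

Note that $g_n^\flat\dot\lambda^y$ is the image of $g_n\lambda^y$ in $R^y$.
Parts (a) and (b) below are versions of \cite[Theorems 3.6 and 3.3]{renault},
and part (c) plays the role of the ideal center decomposition in
\cite{sauvageot,iw}. We give direct proofs in the form we need.

\begin{prop}
\label{prop:compare}
Suppose $L$ is a separable representation of $B_Z$ with measure $\mu$.
\begin{enumerate}
\item[(a)] If $Z$ has a Reiter sequence then $L\prec\Ind\Res L$.
\item[(b)] If $H_y=S_{q(y)}$ for $\mu$-almost every $y$ then
$\Ind\Res L\prec L$.
\item[(c)] If $L$ is irreducible then for $\mu$-almost every $y$ there is a
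primitive ideal $Q\supset\ker\rho_y$ such that $\ker\Ind\Res L=\Ind(y,Q)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\phi\ge0$ be a Borel function on $R$ with
$\int\phi^2d\dot\lambda^y\le1$ for all $y$. The vectors
$\xi\otimes\phi(\dot\eta)=\phi(\dot\eta)\xi(r(\eta))$ span a dense subspace
of $\HH^\sharp$, and
\begin{equation}
\label{eq:coef}
(L^\sharp(f)\,\xi\otimes\phi,\xi\otimes\phi)=\int k(\gamma)
\big(\pi_{r(\gamma)}(f(\gamma))U_\gamma\xi(s(\gamma)),\xi(r(\gamma))\big)
\Delta(\gamma)\neghalf d\nu(\gamma),
\end{equation}
where $k(\gamma)=\int\phi(\gamma\inv\dot\eta)\phi(\dot\eta)
\,d\dot\lambda^{r(\gamma)}(\dot\eta)\in[0,1]$.

Part (a): If $\phi=(g_n^\flat)^{1/2}$ then $k\to1$ pointwise. By dominated
convergence, each vector functional of $L$ is a weak-$*$ limit of vector
functionals of $L^\sharp$ of the same norm. Hence $L\prec L^\sharp$.

Part (b): Let $m^y=s_*(\phi^2\dot\lambda^y)$, a measure on $Z$ of mass at
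most one. For almost every $\gamma$ the source map is injective on
$R^{r(\gamma)}$, by hypothesis. It carries the measures with densities
$\phi(\gamma\inv\,\cdot\,)^2$ and $\phi^2$ to $m^{s(\gamma)}$ and
$m^{r(\gamma)}$. Therefore $k(\gamma)$ is the Hellinger integral
$\int(dm^{s(\gamma)}dm^{r(\gamma)})^{1/2}$. Choose increasing finite
partitions $\mathcal P_j$ generating the Borel sets of $Z$, and put
$h_E(y)=m^y(E)^{1/2}$. The martingale convergence theorem gives
\[
k(\gamma)=\lim_j\sum_{E\in\mathcal P_j}h_E(r(\gamma))h_E(s(\gamma)),
\]
and the sums lie in $[0,1]$. Thus \eqref{eq:coef} is the weak-$*$ limit of
the positive functionals $\sum_E(L(\,\cdot\,)h_E\xi,h_E\xi)$, which have norm
at most $\|\xi\|^2$. If $L(a)=0$ then these all vanish at $a^*a$, so
$L^\sharp(a)(\xi\otimes\phi)=0$. Hence $L^\sharp(a)=0$.

Part (c): Choose ideals $J_n$ of $B_Z$ such that every ideal is the closed
sum of some of them. The set $O_n=\{(y,Q):J_n\not\subset\Ind(y,Q)\}$ is
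invariant. By \eqref{eq:ideal} it is the open set associated to the ideal
$I_n$ generated by all $\langle f,J_ng\rangle$. The projection $e_n$ onto the
closed span of $\Res L(I_n)\HH$ is the direct integral of the corresponding
projections $e_n(y)$ for $\rho_y$. These commute with $\pi_y$, and $U$
intertwines them by \eqref{eq:cov}. Thus $e_n$ commutes with $L$ and is $0$
or $1$. It is $0$ exactly when $J_n\subset\ker\Ind\Res L$.

For almost every $y$ we have $e_n(y)=e_n$ for all $n$. Let $F$ be the hull of
$\ker\rho_y$ for such a $y$. Then $O_n\cap F$ is empty if $e_n=0$ and is
dense in $F$ if $e_n=1$. Since $F$ is a Baire space \cite[3.4.13]{dixmier},
some $(y,Q)\in F$ lies in every $O_n$ of the second kind. The ideals
$\Ind(y,Q)$ and $\ker\Ind\Res L$ contain the same $J_n$, so they are equal.
\end{proof}

\chapter{Fine Structure of Groupoid Crossed Products}
\label{cha:fine}
In Section \ref{sec:stab} we topologize the primitive ideals of the
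stabilizer crossed products and reduce the identification problem to a
formula for closures. Section \ref{sec:main} establishes this formula and
proves the main theorem.

\section{The Stabilizer Space}
\label{sec:stab}
Let $\St$ be the set of pairs $(u,P)$ with $P\in\Prim(A(u)\rtimes S_u)$. We
view it as an invariant subset of $\Prim C$ via $(u,P)\mapsto(S_u,P)$. For
$\Omega\subset\St$ the symbol $\overline\Omega$ always denotes the closure in
$\Prim C$. By Lemma \ref{lem:orbit}, $\Phi(u,P)=\Ind_{S_u}^GP$ defines a map
$\Phi:\St\to\Prim B$, and it is constant on orbits.

\begin{definition}
\label{def:top}
For $\Omega\subset\St$ let $\Omega^+$ be the set of $(u,P)\in\St$ for which
there exists $(H,Q)\in\overline\Omega$ with $H\subset S_u$ and
$\Ind_H^{S_u}Q\subset P$. We say that $\Omega$ is \emph{closed in $\St$} if
$\Omega^+=\Omega$.
\end{definition}

The operation $\Omega\mapsto\Omega^+$ enlarges sets and preserves finite
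unions, so this defines a topology. We give $\St/G$ the quotient topology.
Its $T_0$-ization $(\St/G)^{T_0}$ is obtained by identifying points with the
same closure.

\begin{lemma}
\label{lem:formal}
For every $\Omega\subset\St$ we have
$\Omega^+\subset\Phi\inv(\overline{\Phi(\Omega)})$, and $\Phi$ is continuous.
Suppose that
\begin{equation}
\label{eq:closure}
\Phi\inv(\overline{\Phi(\Omega)})=\Omega^+
\quad\text{for every invariant }\Omega\subset\St.
\end{equation}
Then $\Phi$ is open onto its range and factors to a homeomorphism of
$(\St/G)^{T_0}$ onto its range.
\end{lemma}

\begin{proof}
Suppose $(H,Q)$ witnesses $(u,P)\in\Omega^+$. Induction from $C$ preserves
intersections, so \eqref{eq:pull} and induction in stages give
\[
\bigcap\Phi(\Omega)\subset\Ind_H^GQ=\Ind_{S_u}^G\Ind_H^{S_u}Q
\subset\Phi(u,P).
\]
This proves the inclusion, and hence that preimages of closed sets are
closed. If \eqref{eq:closure} holds then the closed invariant subsets of
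$\St$ are exactly the preimages of closed subsets of $\Prim B$. Since
$\Prim B$ is $T_0$, we get the homeomorphism. Finally, let $O$ be open and
let $\Omega$ be the complement of $G\cdot O$. Then $\Omega^+$ misses $O$ and
is invariant by \eqref{eq:closure}, so $\Omega$ is closed. Thus
$\Phi(O)=\Phi(G\cdot O)$ is open in the range of $\Phi$.
\end{proof}

\section{The Main Result}
\label{sec:main}
Our goal is the following theorem. Amenability of $G$ means topological
amenability \cite{adr}, and it implies that every $S_u$ is amenable.

\begin{theorem}
\label{thm:main}
Suppose $(A,G,\alpha)$ is a separable dynamical system and every stabilizer
of $G$ is amenable. Then \eqref{eq:closure} holds, and $\Phi$ factors to a
homeomorphism of $(\St/G)^{T_0}$ onto its range. If $G$ is amenable then
$\Phi$ is a continuous open surjection and
\[
\Prim(A\rtimes_\alpha G)\cong(\St/G)^{T_0}.
\]
\end{theorem}

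The work is done by the next proposition. We state it for a general marked
space so that we can use it again in Chapter \ref{cha:tame}.

\begin{prop}
\label{prop:key}
Let $\Omega\subset\St$ be invariant and let $u\in X$. Suppose there is a
marked $G$-space $Z$ with proper structure map $q$ such that the following
hold.
\begin{enumerate}
\item[(a)] For each $(v,P')\in\Omega$ there is $y\in Z$ with $H_y=S_v$.
\item[(b)] There are Borel families $(p_n^y)_{y\in q\inv(u)}$ of probability
measures on $G^u$ such that, for all $t\in S_u$ and $y\in q\inv(u)$, the
image of $tp_n^y-p_n^{ty}$ in $H_{ty}\backslash G^u$ tends to zero in norm.
\end{enumerate}
Then $\Phi(u,P)\in\overline{\Phi(\Omega)}$ implies $(u,P)\in\Omega^+$.
\end{prop}

\begin{proof}
Let $\Omega_Z=\{(y,Q)\in\Prim C_Z:(H_y,Q)\in\Omega\}$ and let
$J=\bigcap_{\Omega_Z}\Ind(y,Q)$. Since $q$ is proper, $\iota$ maps $B$ into
$B_Z$, and $\iota\inv(J)=\bigcap\Phi(\Omega)$ by (a) and \eqref{eq:pull}.
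Choose an irreducible $\sigma$ with kernel $P$. By assumption
$\Ind_{S_u}^G\sigma$ factors to an irreducible representation of the
subalgebra $B/\iota\inv(J)$ of $B_Z/J$. Hence there is an irreducible
representation $L$ of $B_Z$, vanishing on $J$, such that $L\circ\iota$
contains $\Ind_{S_u}^G\sigma$ \cite[2.10.2]{dixmier}.

The spectral projection of the invariant $\sigma$-compact set
$q\inv(G\cdot u)$ commutes with $L$. It is nonzero because $L\circ\iota$
contains a representation living on $G\cdot u$. Thus the measure of $L$ is
concentrated on $q\inv(G\cdot u)$. Let $X'$, $G'$ and $B'$ be as in Lemma
\ref{lem:orbit} and let $Z'$ be the fibre product of $X'$ and $Z$ over $X$.
It is a marked $G$-space, and it maps bijectively onto $q\inv(G\cdot u)$. We
identify these two as Borel spaces. Lemma \ref{lem:lift}, applied to
$G\ltimes Z$, gives an irreducible representation $L'$ of $B_{Z'}$ with the
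same disintegration as $L$. Since $G\ltimes Z'=G'\ltimes Z'$, we can restrict
$L'$ to $B'$. By Lemma \ref{lem:orbit} this restriction contains
$\Ind_{S_u}^{G'}\sigma$.

\begin{claim}
The space $Z'$ has a Reiter sequence.
\end{claim}

\begin{proof}[Proof of Claim]
Choose a Borel map $c:G\cdot u\to G_u$ with $r(c(v))=v$, and
$\kappa\in C_c(G)^+$ with $\int\kappa\,d\lambda^u=1$. For $y\in Z'$ over $v$
let $m_n^y$ be the image of $p_n^{c(v)\inv y}\times\kappa\lambda^u$ under
\[
(\zeta,\eta)\mapsto c(v)\,\zeta c(s(\zeta))\,\eta\in G^v.
\]
This is an average of left translates of $\kappa\lambda^u$, so it has a
density with respect to $\lambda^v$ which is jointly Borel. Given $\gamma$
from $v$ to $w$, write $\gamma c(v)=c(w)t$ with $t\in S_u$, and put
$y_0=c(v)\inv y$. Then $\gamma m_n^y-m_n^{\gamma y}$ is the image of
$(tp_n^{y_0}-p_n^{ty_0})\times\kappa\lambda^u$ under the above map for $w$.
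Since $H_{\gamma y}=c(w)H_{ty_0}c(w)\inv$, the class of
$c(w)\zeta c(s(\zeta))\eta$ in $H_{\gamma y}\backslash G^w$ depends only on
$H_{ty_0}\zeta$ and $\eta$. The claim now follows from (b).
\end{proof}

By parts (a) and (c) of Proposition \ref{prop:compare}, for almost every $y$
there is $Q\supset\ker\rho_y$ such that $\ker L'\supset\Ind(y,Q)$, the
induction taking place in $B_{Z'}$. The representations $\rho_y$ are the same
for $L$ and $L'$. Thus Lemma \ref{lem:resind}, applied to $L$, lets us choose
$y$ so that $(y,Q)\in\overline{\Omega_Z}$. Then
$(H_y,Q)\in\overline\Omega$. Since $\overline\Omega$ is invariant and
induction is constant on orbits, we may assume that $y$ lies over $u$.
Restricting to $B'$ and using \eqref{eq:pull} for $G'$, we obtain
\[
\Ind_{S_u}^{G'}P\supset\Ind_{H_y}^{G'}Q=\Ind_{S_u}^{G'}\Ind_{H_y}^{S_u}Q.
\]
Now $\Ind_{S_u}^{G'}$ is a Rieffel correspondence, and hence an isomorphism
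of ideal lattices. It follows that $P\supset\Ind_{H_y}^{S_u}Q$.
\end{proof}

We also need to know that $\Phi$ is onto. For $C^*(G)$ the amenable case
below is \cite[Theorem 2.1]{iw}, and the $T_0$ case is in
\cite[Section 6.2]{thesis}.

\begin{prop}
\label{prop:onto}
If $G$ is amenable then $\Phi$ is surjective. If $G\unit/G$ is $T_0$ then
every irreducible representation of $B$ is induced from an irreducible
representation of some $A(u)\rtimes S_u$, which is unique up to equivalence
and the action of $G$.
\end{prop}

\begin{proof}
Let $L$ be irreducible. Apply Lemma \ref{lem:lift} with $Z=\Sigma\unit$ and
$\theta(v)=S_v$. If $G$ is amenable then there are continuous $g_n\ge0$ on
$G$ with $\int g_n\,d\lambda^v=1$ and
$\int|g_n(\gamma\inv\eta)-g_n(\eta)|\,d\lambda^{r(\gamma)}(\eta)\to0$
\cite[Section 2.2]{adr}. These pull back to a Reiter sequence for $Z$. The
three parts of Proposition \ref{prop:compare} now give
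$\ker L^\theta=\Ind(S_v,Q)$ for some $(v,Q)\in\St$. By \eqref{eq:pull},
$\ker L=\Phi(v,Q)$.

If $G\unit/G$ is $T_0$ then countably many invariant open sets separate the
orbits, and each of them is null or conull. Hence the measure of $L$ is
concentrated on a unique orbit, and Lemma \ref{lem:orbit} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $u$ and let $Z=\Sigma\unit$. Since $S_u$ is amenable, there are
probability measures $p_n$ on $S_u\subset G^u$ with $\|tp_n-p_n\|\to0$ for
all $t\in S_u$. Proposition \ref{prop:key} applies with $p_n^y=p_n$, so
\eqref{eq:closure} holds. The rest follows from Lemma \ref{lem:formal} and
Proposition \ref{prop:onto}.
\end{proof}

\chapter{Tame Groupoids}
\label{cha:tame}
Amenability of the stabilizers is not necessary for \eqref{eq:closure}, as
\cite{goehle2} already shows. In Section \ref{sec:tame} we state the exact
condition. We prove that it is sufficient in Section \ref{sec:suff} and that
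it is necessary in Section \ref{sec:nec}.

\section{The Optimal Hypothesis}
\label{sec:tame}
The following is a local version of Yu's property A \cite{yu} for the orbits
of $G$.

\begin{definition}
\label{def:tame}
We say that $G$ is \emph{tame at $u$} if for every compact $K\subset G$ and
$\epsilon>0$ there are a compact $K'\subset G$, a neighborhood $V$ of $u$ in
$X$, and probability measures $m_v$ on $K'\cdot v$ for $v\in V$ such that
\[
\|m_{r(\gamma)}-m_{s(\gamma)}\|\le\epsilon
\qquad\text{for all }\gamma\in K\cap G|_V.
\]
No regularity in $v$ is required. We say that $G$ is \emph{tame} if it is
tame at every unit.
\end{definition}

\begin{theorem}
\label{thm:tame}
Suppose $G$ is a second countable, locally compact Hausdorff groupoid with a
Haar system. The following are equivalent.
\begin{enumerate}
\item[(a)] $G$ is tame.
\item[(b)] Formula \eqref{eq:closure} holds for every separable
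$(A,G,\alpha)$.
\item[(c)] For every separable $(A,G,\alpha)$, the map $\Phi$ factors to a
homeomorphism of $(\St/G)^{T_0}$ onto its range.
\item[(d)] Statement (c) holds whenever $A$ is commutative.
\end{enumerate}
\end{theorem}

By Lemma \ref{lem:formal}, (b) implies (c), and (c) trivially implies (d).
Both remaining implications use a marked space built from data along the
orbits. It is an analogue of the fibrewise compactifications in \cite{ad}.

\begin{lemma}
\label{lem:hull}
Let $Y$ be a disjoint union of copies of orbits in $X$, with the obvious
action of $G$ and map $q:Y\to X$. For each $i\in\mathbb N$ let
$(\mu_x^i)_{x\in Y}$ be complex Radon measures on $G\times G$ such that
$\mu_x^i$ is concentrated on $G^{q(x)}\times G^{q(x)}$,
$\mu_{\gamma x}^i=\gamma\mu_x^i$, and
$\sup_x|\mu_x^i|(K\times G)<\infty$ for each compact $K$.

Then there are a marked $G$-space $Z$ with proper structure map and an
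equivariant map $x\mapsto\hat x$ from $Y$ onto a dense subset of $Z$ such
that $H_{\hat x}=S_{q(x)}$. Each family $\mu^i$ extends to a vaguely
continuous equivariant family on $Z$. For $f\in C_c(G\times G)$ the function
\begin{equation}
\label{eq:kernel}
(\gamma,y)\mapsto\int f(\zeta,\gamma\inv\zeta')\,d\mu_y^i(\zeta,\zeta')
\end{equation}
is continuous on $G\ltimes Z$.
\end{lemma}

\begin{proof}
The vague closure $\mathcal M_i$ of $\{\mu_x^i\}$ is compact and metrizable.
Let $Z$ be the closure in $\Sigma\unit\times\prod_i\mathcal M_i$ of the
points $\hat x=(S_{q(x)},(\mu_x^i)_i)$, and let $H_y$ and $\mu_y^i$ be the
coordinates of $y$. Then $Z$ is proper over $X$ and $\mu_y^i$ is concentrated
on $G^{q(y)}\times G^{q(y)}$.

Suppose $\gamma_k\to\gamma$ and $y_k\to y$ with $s(\gamma_k)=q(y_k)$.
Consider $(\gamma',\zeta,\zeta')\mapsto f(\gamma'\zeta,\gamma'\zeta')$ on the
closed set of composable triples with
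$\gamma'\in\{\gamma_k\}\cup\{\gamma\}$. It extends to some
$F\in C_c(G\times G\times G)$, and
$F(\gamma_k,\cdot,\cdot)\to F(\gamma,\cdot,\cdot)$ uniformly with supports in
a fixed compact set. Hence $\gamma_k\mu_{y_k}^i\to\gamma\mu_y^i$. The same
argument shows that \eqref{eq:kernel} is continuous.

Now let $\hat x_k\to y$ and $s(\gamma)=q(y)$. Since $s$ is open, we may pass
to a subsequence and find $\gamma_k\to\gamma$ with $s(\gamma_k)=q(x_k)$. Then
$\gamma y=\lim\widehat{\gamma_kx_k}\in Z$, so $Z$ is a $G$-space. If
$\gamma\in H_y$ we can take $\gamma_k\in S_{q(x_k)}$, and this gives
$\gamma y=y$.
\end{proof}

\section{Sufficiency}
\label{sec:suff}

\begin{proof}[Proof that (a) implies (b) in Theorem \ref{thm:tame}]
Fix $u$ and an invariant $\Omega$. We will verify the hypotheses of
Proposition \ref{prop:key}. Since $\Prim C$ is second countable, $\Omega$
contains a countable union of orbits $\Omega_0$ with
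$\overline{\Omega_0}=\overline\Omega$. Then $\Omega_0^+=\Omega^+$, and
$\overline{\Phi(\Omega_0)}=\overline{\Phi(\Omega)}$ by Lemma
\ref{lem:formal}. We may therefore assume that $\Omega$ lies over a countable
union of orbits $Y\subset X$.

Choose increasing compact sets $K_n$ whose interiors exhaust $G$, with $u$ in
the interior of $K_1$. Tameness for $(K_n,1/n)$ gives $K_n'$, an open set
$V_n$ contained in the interior of $K_1$, and measures $m_v^n$. We begin by
replacing these with Borel families of measures on $G$.

For $w\in V_n\cap Y$ lift $m_w^n$ through $s$ to a probability measure
$l_w$ on $(K_n')\inv\cap G^w$. The set $K_1\cdot w$ is a neighborhood of $w$
in the second countable space $G_w/S_w$. Hence countably many such sets cover
$V_n\cap Y$, and we can partition $V_n\cap Y$ into Borel pieces, each lying
in some $K_1\cdot w$. On such a piece choose $c(v)\in K_1\cap G_w^v$ in a
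Borel fashion and set $\tilde m_v^n=c(v)l_w$. This is a Borel family of
probability measures on the fibres $G^v$, supported in a fixed compact set.
Since $s_*\tilde m_v^n=m_w^n$, we have $\|s_*\tilde m_v^n-m_v^n\|\le1/n$.

For $v\in Y$ define
\[
\mu_v^n(f)=\int_{s\inv(V_n)}\int f(\eta,\eta\zeta)
\,d\tilde m_{s(\eta)}^n(\zeta)\,d\lambda^v(\eta),
\]
and let $Z$ be given by Lemma \ref{lem:hull}. Hypothesis (a) of Proposition
\ref{prop:key} is clear. Choose $\kappa_n\in C_c(G)^+$, supported in
$K_1\cap G|_{V_n}$, with $\int\kappa_n\,d\lambda^v=1$ for $v$ in a
neighborhood $V_n'\subset V_n$ of $u$. Put
\[
p_n^y(f)=\int\kappa_n(\eta)f(\zeta)\,d\mu_y^n(\eta,\zeta).
\]
For fixed $n$ these are positive measures, supported in one compact set,
which depend continuously on $y$. If $v\in V_n'\cap Y$ then $p_n^{\hat v}$ is
a probability measure and
\[
\|s_*p_n^{\hat v}-m_v^n\|\le\int\kappa_n(\eta)
\|s_*\tilde m_{s(\eta)}^n-m_{r(\eta)}^n\|\,d\lambda^v(\eta)\le2/n.
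\]
By continuity, $p_n^y$ is a probability measure on $G^u$ for $y\in q\inv(u)$.

Fix such a $y$ and $t\in S_u$, and take $n$ so large that $t$ is in the
interior of $K_n$. Choose $v_k\in Y$ with $\hat v_k\to y$ and
$\gamma_k\to t$ with $s(\gamma_k)=v_k$. Let $w_k=r(\gamma_k)$, so that
$\hat w_k\to ty$. Suppose $\psi\in C_c(R)$ and $|\psi|\le1$. The function
$\psi(\,\cdot\,,\hat w_k)$ on $G^{w_k}$ is invariant under $S_{w_k}$, so it
factors through $s$. Thus for large $k$,
\[
\Big|\int\psi(\zeta,\hat w_k)\,
d(\gamma_kp_n^{\hat v_k}-p_n^{\hat w_k})(\zeta)\Big|
\le\|s_*p_n^{\hat v_k}-s_*p_n^{\hat w_k}\|\le5/n.
\]
Letting $k\to\infty$ gives the same bound for the integral of
$\psi(\,\cdot\,,ty)$ against $tp_n^y-p_n^{ty}$. Every function in
$C_c(H_{ty}\backslash G^u)$ of norm at most one arises in this way, so
hypothesis (b) holds.
\end{proof}

\section{Necessity}
\label{sec:nec}
Let $\Lambda$ be a metric space of bounded geometry. It has \emph{property A}
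if, for all $R,\epsilon>0$, there are probability measures $m_v$ on
$\Lambda$, supported within a bounded distance of $v$, such that
$\|m_v-m_w\|\le\epsilon$ whenever $d(v,w)\le R$. A \emph{ghost} is a norm
limit of finite propagation operators on $\ell^2(\Lambda)$ whose matrix
entries vanish at infinity. We will use the following result.

\begin{theorem}[Roe--Willett {\cite[Theorem 1.3]{rw}}]
\label{thm:ghost}
A metric space of bounded geometry without property A admits a noncompact
ghost.
\end{theorem}

The idea of applying this theorem to a net inside a locally compact object is
due to Brodzki, Cave and Li \cite{bcl}, who used it to study exactness of
groups.

\begin{proof}[Proof that (d) implies (a) in Theorem \ref{thm:tame}]
Suppose tameness fails at $u$ for the pair $(K,\epsilon)$. Let
$V_1\supset V_2\supset\cdots$ be a basis of relatively compact open
neighborhoods of $u$. Choose $\kappa\in C_c(G)^+$ which is one near
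$\overline{V_1}$, and a compact symmetric set $D\supset\supp\kappa$. Let
$K_j\supset D$ be increasing compact symmetric sets whose interiors exhaust
$G$.

\emph{Step 1: A ghost.} Call $E\subset V_1$ separated if the sets $D\cdot v$
for $v\in E$ are disjoint. If $K'$ is compact then
$K'\cap r\inv(\overline{V_1})$ is covered by finitely many open sets $W$ with
$WW\inv\subset D$. Each $W\cdot w$ contains at most one point of a separated
set. Hence there is a constant $N(K')$ such that
\begin{equation}
\label{eq:bg}
|E\cap K'\cdot w|\le N(K')
\qquad\text{for all separated $E$ and all $w\in X$.}
\end{equation}

Let $E_n$ be a maximal separated subset of $V_n$, so that each $v\in V_n$
lies in $D^2\cdot v'$ for some $v'\in E_n$. We cannot choose probability
measures $m_v$ on $E_n\cap K_n\cdot v$, for $v\in E_n$, so that
$\|m_v-m_w\|\le\epsilon$ whenever $w\in D^2KD^2\cdot v$. If we could then
setting $m_v=m_{v'}$ on $V_n$ would verify tameness for $(K,\epsilon)$. Each
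$m_v$ ranges over a compact simplex, and the conditions only link points in
the same orbit. Thus the choice is already impossible for $v$ in some finite
set $\Lambda_n\subset E_n$ contained in a single orbit $Y_n$.

Let $\Lambda=\coprod\Lambda_n\subset Y=\coprod Y_n$ and
$\mathcal E_j=\coprod_n\{(v,w)\in\Lambda_n\times\Lambda_n:v\in K_j\cdot w\}$.
The subsets of $\Lambda\times\Lambda$ which lie in some $\mathcal E_j$, up to
a finite set, form a connected, countably generated coarse structure. It
comes from a metric \cite[Theorem 2.55]{roe}, which has bounded geometry by
\eqref{eq:bg}. Property A fails, since for large $n$ it would provide the
forbidden measures on $\Lambda_n$. Let $T$ be a noncompact ghost. Passing to
the block diagonal part changes a finite propagation operator by one of
finite rank, and so changes $T$ by a compact. We may therefore assume that
$T=\bigoplus T_n$ with $\limsup\|T_n\|>0$, and that $T$ is the norm limit of
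operators $T^i$, each supported in some $\mathcal E_j$.

\emph{Step 2: The Hilbert spaces.} For $v\in X$ we write $\beta^v$,
$\Delta_v$ and $\omega$ for the data attached to the points
$S_v\in\Sigma\unit$. Given $x\in Y$ over $v$, let $\HH_x$ be the Hausdorff
completion of $C_c(G_v)$ with respect to
\[
(f,g)=\int_{S_v}g^**f(t)\,\Delta_v(t)\neghalf d\beta^v(t).
\]
For $\eta\in G_v$ the map
$f\mapsto\omega(\eta)^{\frac12}f(\,\cdot\,\eta\inv)$ is a unitary from
$\HH_{\eta x}$ to $\HH_x$, and it is the identity when $\eta\in S_v$. We use
these maps to identify all $\HH_x$ for $x\in Y_n$ with one space $\HH_n$.

For $v\in\Lambda_n$ let $\ell(v)$ be the norm of $\kappa|_{G_v}$ in $\HH_v$
and let $e_v=\ell(v)\inv\kappa|_{G_v}$. The function
$H\mapsto\int\kappa^**\kappa\,\Delta_H\neghalf d\beta^H$ is continuous and
positive on the compact set of subgroups over $\overline{V_1}$. Hence $\ell$
is bounded away from zero. The vectors $e_v$ are orthonormal because
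$\Lambda_n$ is separated. We regard $T_n$ and $T_n^i$ as operators on $\HH_n$
supported on their span.

A function $F$ on $G\ltimes Y_n$ acts on $\HH_x$, when the integral makes
sense, by
\begin{equation}
\label{eq:act}
Fh(\eta)=\int F(\gamma,\eta x)h(\gamma\inv\eta)\,d\lambda^{r(\eta)}(\gamma).
\end{equation}
For $f,g\in C_c(G_v)$ the function
$F(\gamma,\eta x)=\int f(\eta t)\overline{g(\gamma\inv\eta t)}\,d\beta^v(t)$
acts as the rank one operator $h\mapsto(h,g)f$. Indeed,
$Fh=\int f(\,\cdot\,t)\,g^**h(t\inv)\,d\beta^v(t)$, and
$f(\,\cdot\,t)=\Delta_v(t)\neghalf f$ in $\HH_x$.

\emph{Step 3: The coefficient algebra.} Fix $i$, and suppose $T^i$ is
supported in $\mathcal E_j$. For $(v,w)\in\mathcal E_j$ choose
$\gamma_{vw}\in K_j$ with source $w$ and range $v$. In $\HH_v$ we have
$e_w=\ell(w)\inv\omega(\gamma_{vw})\neghalf\kappa(\,\cdot\,\gamma_{vw})$. For
$x\in Y_n$ define
\[
\mu_x^i(f)=\sum_{v,w\in\Lambda_n}T^i(v,w)\,
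\frac{\omega(\gamma_{vw})\neghalf}{\ell(v)\ell(w)}
\int_{S_v}f(\eta_vt,\eta_vt\gamma_{vw})\,d\beta^v(t),
\]
where $\eta_v$ is any element with source $v$ and range $q(x)$. This family
is equivariant. Let us bound $|\mu_x^i|(K'\times G)$ for compact $K'$. A
point $v$ contributes only if we can take $\eta_v\in K'$. By \eqref{eq:bg},
boundedly many pairs $(v,w)$ contribute. Their coefficients are bounded, as
are the numbers $\beta^v((K')\inv K')$.

Let $Z$ be given by Lemma \ref{lem:hull} and let $A=C_0(Z)$, with $G$ acting
by translation. The function
\[
F^i(\gamma,y)=\int\kappa(\zeta)\kappa(\gamma\inv\zeta')
\,d\mu_y^i(\zeta,\zeta')
\]
is continuous on $G\ltimes Z$. It vanishes unless $\gamma\in DK_jD$, so it
has compact support and defines an element of $B=A\rtimes G$.

For $x\in Y$ over $v$ the group $S_v$ fixes $\hat x$. Evaluation at $\hat x$
and the trivial representation of $S_v$ thus give a character $\chi_x$ of
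$A(v)\rtimes S_v$, and $\gamma\cdot\chi_x=\chi_{\gamma x}$. For $x\in Y_n$
the representation $\Ind_{S_v}^G\chi_x$ is the action \eqref{eq:act} on
$\HH_n$, which we call $\Pi_n$. By Step 2, $\Pi_n(F^i)=T_n^i$. Since
$\bigoplus\Pi_n$ has closed range, there is $a\in B$ with $\Pi_n(a)=T_n$ for
all $n$. Let
\[
\Omega_N=\{(q(x),\ker\chi_x):x\in Y_n,\ n\ge N\}\subset\St.
\]

\emph{Step 4: A limit which detects $a$.} Choose unit vectors $\xi_n$ in the
span of $\{e_v:v\in\Lambda_n\}$ with $\|T_n\xi_n\|=\|T_n\|$. A subsequence of
the states $(\Pi_n(\,\cdot\,)\xi_n,\xi_n)$ converges to a positive functional
$\varphi$ with $\varphi(a^*a)>0$. It vanishes on $\bigcap\Phi(\Omega_N)$ for
every $N$. If $h\in C_0(X)$ vanishes on $D\cdot u$ then
\[
\|\Pi_n(h)\xi_n\|\le\sup\{|h(v)|:v\in D\cdot\overline{V_n}\}\to0.
\]
Hence the GNS vector of $\varphi$ lies in the spectral subspace of
$D\cdot u$, and the GNS representation lives on $G\cdot u$. By Lemma
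\ref{lem:orbit} it is induced from $S_u$, so its kernel is an intersection of
ideals $\Phi(u,P)$. We can therefore choose $P$ such that
\begin{equation}
\label{eq:detect}
a\notin\Phi(u,P)\qquad\text{and}\qquad
\Phi(u,P)\in\overline{\Phi(\Omega_N)}\ \text{ for all }N.
\end{equation}

\emph{Step 5: Subgroup limits do not detect $a$.}

\begin{claim}
Suppose $x_k\in Y_{n_k}$, $(S_{q(x_k)},\ker\chi_{x_k})\to(H,Q)$ in $\Prim C$,
and $a\notin\Ind_H^GQ$. Then some $n$ occurs infinitely often among the
$n_k$, and $(H,Q)=(S_{q(x)},\ker\chi_x)$ for some $x\in Y_n$.
\end{claim}

\begin{proof}[Proof of Claim]
There are compactly supported sections $f$ and $g$ on $G\ltimes\Sigma\unit$
such that $c=\langle g,\iota(a)f\rangle\in C$ does not lie in the ideal
$(H,Q)$. The norm of $c$ is lower-semicontinuous on $\Prim C$, so
$|\chi_{x_k}(c)|$ is eventually bounded away from zero. Now
$\chi_{x_k}(c)=(T_{n_k}f_k,g_k)$, where $f_k,g_k\in\HH_{x_k}$ are the vectors
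determined by $f$ and $g$. These have bounded norm and are supported in a
fixed compact set $K'$. They are orthogonal to $e_v$ unless
$v\in DK'\cdot q(x_k)$, which holds for at most $N(DK')$ points of
$\Lambda_{n_k}$. Hence there are $v_k,w_k\in\Lambda_{n_k}$ in this set such
that $|T(v_k,w_k)|$ is bounded away from zero.

Since $T$ is a ghost, we may pass to a subsequence on which $n_k=n$ and
$v_k=v$. Write $v=\gamma_kx_k$ with $\gamma_k\in DK'$, and pass to another
subsequence so that $\gamma_k\to\gamma$. By continuity of the action, the
constant sequence $(S_v,\ker\chi_v)$ converges to $\gamma\cdot(H,Q)$. This
point is a maximal ideal of $C$, so it equals $\gamma\cdot(H,Q)$.
\end{proof}

If $(u,P)$ were in every $\Omega_N$ we could apply the claim to a constant
sequence with $n_k\to\infty$, which is absurd. So fix $N$ with
$(u,P)\notin\Omega_N$ and let
\[
\Omega=\Omega_N\cup\{(v,P')\in\St:a\in\Phi(v,P')\}.
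\]
The second set is closed because $\Phi$ is continuous. Suppose $(H,Q)$
witnesses $(v,P')\in\Omega_N^+$. By the claim, either
$a\in\Ind_H^GQ\subset\Phi(v,P')$, or $(H,Q)\in\Omega_N$. In the second case
$H=S_v$ and $Q$ is maximal, so $P'=Q$. Thus $\Omega$ is closed and invariant.
By \eqref{eq:detect}, $(u,P)\notin\Omega$ although
$\Phi(u,P)\in\overline{\Phi(\Omega)}$. Hence $\Omega$ is not the preimage of
a closed set, and (d) fails.
\end{proof}

\chapter{Examples and Applications}
\label{cha:examples}
We first return to the spectrum and to groupoid algebras, and then give two
examples with nonamenable stabilizers. Let $\widehat\St$ be the disjoint
union of the spectra $(A(u)\rtimes S_u)\sidehat$, with the topology pulled
back from $\St$ by taking kernels.

\begin{corr}
\label{cor:spec}
Suppose $(A,G,\alpha)$ is a separable dynamical system, $G\unit/G$ is $T_0$,
and $G$ is tame. Then induction factors to a homeomorphism of
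$\widehat\St/G$ onto $(A\rtimes G)\sidehat$. Furthermore, $G$ is tame if its
stabilizers are amenable or vary continuously.
\end{corr}

\begin{proof}
The map is a bijection by Proposition \ref{prop:onto}. By Theorem
\ref{thm:tame}, the closed invariant subsets of $\widehat\St$ are exactly the
preimages of closed subsets of $\Prim B$, so it is a homeomorphism. For the
last statement it suffices to verify \eqref{eq:closure} for all $A$. For
amenable stabilizers this is Theorem \ref{thm:main}. For continuous
stabilizers apply Proposition \ref{prop:key} with $Z=X$, $H_v=S_v$, and $p_n$
the point mass at $u$.
\end{proof}

When the stabilizers vary continuously, $\St$ is the closed subset
$\Prim(A\rtimes S)$ of $\Prim C$ and $\Omega^+=\overline\Omega$. Corollary
\ref{cor:spec} then reduces to the main theorems of \cite{thesis} and
\cite{goehle2}.

Next, suppose $A=C_0(X)$ and the stabilizers are abelian, so that $\St$
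consists of the pairs $(u,\chi)$ with $\chi\in\widehat{S_u}$. In
\cite[Section 3]{vww} van Wyk and Williams give this set a second countable
topology. They show that $(u_n,\chi_n)\to(u,\chi)$ if and only if every
subsequence has a subsequence along which
$(S_{u_n},\chi_n)\to(H,\chi|_H)$ for some $H\subset S_u$. They expected the
following to hold in most circumstances.

\begin{corr}
Suppose $G$ has abelian stabilizers and $\St$ carries the topology of
\cite{vww}. Then induction factors to a homeomorphism of $(\St/G)^{T_0}$ onto
its range in $\Prim C^*(G)$. The range is all of $\Prim C^*(G)$ if $G$ is
amenable or $G\unit/G$ is $T_0$.
\end{corr}

\begin{proof}
For $\chi'\in\widehat H$ we have $\chi\prec\Ind_H^{S_u}\chi'$ if and only if
$\chi|_H=\chi'$. Thus $\Omega^+$ is the closure of $\Omega$ in the topology
of \cite{vww}, and that topology agrees with ours. Now apply Theorem
\ref{thm:main} and Proposition \ref{prop:onto}.
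\end{proof}

\begin{remark}
For \'etale $G$, \cite[Theorem A]{cn2} characterizes
$\Phi(u,P)\in\overline{\Phi(\Omega)}$ by the condition
$\bigcap\Ind_H^{S_u}Q\subset P$, where the intersection is over all
$(H,Q)\in\overline\Omega$ with $H\subset S_u$. This condition follows from
$(u,P)\in\Omega^+$, and it implies $\Phi(u,P)\in\overline{\Phi(\Omega)}$ as
in Lemma \ref{lem:formal}. Hence Theorem \ref{thm:main} extends that result
to all amenable groupoids and all coefficient algebras, and shows that one
term of the intersection always suffices.
\end{remark}

\begin{example}
Let $SL_n(\R)$ act on $\R^n$, with $n\ge2$. The stabilizer at the origin is
not amenable and is a point of discontinuity. Nevertheless the transformation
groupoid is tame. Let $m_0$ be the point mass at $0$. For $v\ne0$ let $m_v$
be the normalized restriction of $|w|^{-n}dw$ to the shell where
$\big|\log|w|-\log|v|\big|\le N$. This shell lies in $K'v$ for a compact
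$K'\subset SL_n(\R)$ depending only on $N$, and
\[
\|m_{gv}-m_v\|\le N\inv\log\max(\|g\|,\|g\inv\|).
\]
There are only two orbits, so Corollary \ref{cor:spec} describes the topology
on the unitary dual of $\R^n\rtimes SL_n(\R)$ in terms of the stabilizers.
\end{example}

Our last example is a variant of the construction in \cite{hls}. It shows
that the hypothesis on the stabilizers in \cite{thesis} cannot simply be
deleted, even for scalar coefficients.

\begin{example}
\label{ex:box}
Let $\Gamma$ be a countable nonamenable group with a decreasing sequence of
finite index normal subgroups $\Gamma_n$ intersecting trivially. Let
$X=\{\infty\}\cup\coprod\Gamma/\Gamma_n$ be the one point compactification,
$G=\Gamma\ltimes X$ and $A=C(X)$. The orbit space is Hausdorff. Let $\Omega$
consist of the trivial characters of $S_v$ for $v\ne\infty$, together with
all $(\infty,P)$ such that $P$ contains the kernel of the regular
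representation of $\Gamma$. Since $\Gamma_n\to\{e\}$, the set $\Omega$ is
closed and invariant. It does not contain the trivial character at $\infty$,
because $\Gamma$ is not amenable. However, the constant unit vectors in the
induced representations $\ell^2(\Gamma/\Gamma_n)$ define states which
converge to that character. Thus $\Omega$ is not the preimage of a closed
set. In particular, for a countable residually finite group $\Gamma$, the
identification holds for all algebras $C^*(\Gamma\ltimes X)$ if and only if
$\Gamma$ is amenable.
\end{example}

\begin{remark}
Two limitations should be noted. Theorem \ref{thm:tame} concerns the range of
$\Phi$, and we only prove that this is all of $\Prim(A\rtimes G)$ when $G$ is
amenable or $G\unit/G$ is $T_0$. Also, as in \cite{thesis}, our stabilizers
are those of the action on $G\unit$. We do not treat the smaller stabilizers
of the action on a non-Hausdorff space $\Prim A$.
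\end{remark}

\begin{thebibliography}{99}
\bibitem{ad} C. Anantharaman-Delaroche, \emph{Exact groupoids},
arXiv:1605.05117.
\bibitem{adr} C. Anantharaman-Delaroche and J. Renault, \emph{Amenable
groupoids}, L'Enseignement Math\'ematique, Geneva, 2000.
\bibitem{baggett} L. Baggett, \emph{A description of the topology on the dual
spaces of certain locally compact groups}, Trans. Amer. Math. Soc.
\textbf{132} (1968), 175--215.
\bibitem{bcl} J. Brodzki, C. Cave and K. Li, \emph{Exactness of locally
compact groups}, Adv. Math. \textbf{312} (2017); arXiv:1603.01829.
\bibitem{cn1} J. Christensen and S. Neshveyev, \emph{The primitive spectrum
of $C^*$-algebras of \'etale groupoids with abelian isotropy},
arXiv:2405.02025.
\bibitem{cn2} J. Christensen and S. Neshveyev, \emph{The ideal structure of
$C^*$-algebras of \'etale groupoids with isotropy groups of local polynomial
growth}, arXiv:2412.11805.
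\bibitem{cn3} J. Christensen and S. Neshveyev, \emph{The ideal structure of
Exel--Pardo algebras and their higher rank analogues}, arXiv:2605.23728.
\bibitem{dixmier} J. Dixmier, \emph{$C^*$-algebras}, North-Holland, 1977.
\bibitem{ee} S. Echterhoff and H. Emerson, \emph{Structure and $K$-theory of
crossed products by proper actions}, Expo. Math. \textbf{29} (2011).
\bibitem{fell} J. M. G. Fell, \emph{Weak containment and induced
representations of groups. II}, Trans. Amer. Math. Soc. \textbf{110} (1964),
424--447.
\bibitem{glimm} J. Glimm, \emph{Families of induced representations}, Pacific
J. Math. \textbf{12} (1962).
\bibitem{thesis} G. Goehle, \emph{Groupoid crossed products}, Ph.D. thesis,
Dartmouth College, 2009; arXiv:0905.4681.
\bibitem{goehle2} G. Goehle, \emph{The Mackey machine for crossed products by
regular groupoids. II}, Rocky Mountain J. Math. \textbf{42} (2012);
arXiv:0908.1434.
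\bibitem{gr} E. Gootman and J. Rosenberg, \emph{The structure of crossed
product $C^*$-algebras: a proof of the generalized Effros--Hahn conjecture},
Invent. Math. \textbf{52} (1979).
\bibitem{hls} N. Higson, V. Lafforgue and G. Skandalis, \emph{Counterexamples
to the Baum--Connes conjecture}, Geom. Funct. Anal. \textbf{12} (2002).
\bibitem{iw} M. Ionescu and D. P. Williams, \emph{The generalized
Effros--Hahn conjecture for groupoids}, Indiana Univ. Math. J. \textbf{58}
(2009); arXiv:0807.4683.
\bibitem{iwfell} M. Ionescu and D. P. Williams, \emph{Irreducible induced
representations of Fell bundle $C^*$-algebras}, Trans. Amer. Math. Soc.
\textbf{367} (2015); arXiv:1305.2843.
\bibitem{mw} P. S. Muhly and D. P. Williams, \emph{Renault's equivalence
theorem for groupoid crossed products}, New York J. Math. Monographs
\textbf{3}, 2008.
\bibitem{neumann} K. Neumann, Ph.D. thesis, Universit\"at M\"unster, 2011.
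\bibitem{ramsay} A. Ramsay, \emph{Virtual groups and group actions}, Adv.
Math. \textbf{6} (1971).
\bibitem{renault} J. Renault, \emph{The ideal structure of groupoid crossed
product $C^*$-algebras}, J. Operator Theory \textbf{25} (1991).
\bibitem{roe} J. Roe, \emph{Lectures on coarse geometry}, Amer. Math. Soc.,
2003.
\bibitem{rw} J. Roe and R. Willett, \emph{Ghostbusting and property A}, J.
Funct. Anal. \textbf{266} (2014); arXiv:1303.6532.
\bibitem{sauvageot} J.-L. Sauvageot, \emph{Id\'eaux primitifs de certains
produits crois\'es}, Math. Ann. \textbf{231} (1977).
\bibitem{vww} D. W. van Wyk and D. P. Williams, \emph{The primitive ideal
space of groupoid $C^*$-algebras for groupoids with abelian isotropy},
arXiv:2108.02277.
\bibitem{williams} D. P. Williams, \emph{The topology on the primitive ideal
space of transformation group $C^*$-algebras and C.C.R. transformation group
$C^*$-algebras}, Trans. Amer. Math. Soc. \textbf{266} (1981), 335--359.
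\bibitem{yu} G. Yu, \emph{The coarse Baum--Connes conjecture for spaces which
admit a uniform embedding into Hilbert space}, Invent. Math. \textbf{139}
(2000).
\end{thebibliography}

\end{document}
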